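# Condensate and quasicondensate in a weakly interacting one-dimensional Bose gas with an arbitrary number of particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine rigorously the number $N_j$ of atoms with momentum $2\pi\hbar j/L$ in the ground state of $N$ point bosons on a ring. Let $\beta=\nu_0m/(\pi^2\hbar^2n)\to0$ and $N\sqrt\beta\to\infty$, with no other relation between $N$ and $\beta$. Then
$$\frac{N_0}{N}=\left(\frac{e^{2-\gamma_E}+o(1)}{2N\sqrt\beta}\right)^{\eta},\qquad \frac{N_j}{N_0}=\frac{\eta\,(1+o(1))}{2|j|^{1-\eta}}\quad\text{for }1\le|j|\le(N\sqrt\beta)^{1/10}.$$
Here $\gamma_E$ is Euler's constant and $\eta\sim\sqrt\beta/2$ is the exact Luttinger exponent. This proves Popov's value of the amplitude and covers the whole crossover from condensate to quasicondensate. In particular, as $\beta\to0$, the condensation is complete if and only if $\sqrt\beta\ln N\to0$. For fixed $j\ne0$, the supremum of $N_j/N$ over all couplings is $[2e|j|(\ln N-\ln\ln N+C_j+o(1))]^{-1}$, with an explicit $C_j$.

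## 1. Introduction

This work concerns the occupation of the lowest one-particle levels in the ground state of a periodic one-dimensional Bose gas with repulsion $\nu_0\delta(x)$ and density $n=N/L$. If $\beta\to0$ at fixed $N$, all atoms occupy the level $j=0$ and form a condensate. If $N\to\infty$ at fixed $\beta$, one expects a power-law decay of the density matrix $F_1(R)$, that is, a quasicondensate. A finite system lies between these limits. For it, Tomchenko [1] obtained
$$\frac{N_0}{N}\approx\left(\frac{2}{N\sqrt\beta}\right)^{\sqrt\beta/2},\qquad N_j\approx\frac{N_0\sqrt\beta}{4|j|^{1-\sqrt\beta/2}},\tag{1}$$
and concluded that the quasicondensate can be fragmented over several levels. Formulae (1) come from the first term of a series for $\ln F_1$, evaluated on an approximate wave function. Their errors were not bounded.

The power law and its weak-coupling amplitude go back to hydrodynamic and density–phase expansions [2–5], which are not rigorous either. To our knowledge, published proofs of condensation need $\beta$ to decrease as a power of $N$, for example $\beta\lesssim N^{-2}$ in [6]. The Bethe-ansatz asymptotics [7–10] are taken at fixed $\beta$, and they give the amplitude through Fredholm determinants that become singular as $\beta\to0$. Neither of these two approaches controls the region $\sqrt\beta\ln N\sim1$, where the condensate disappears and the fragmentation is strongest.

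We treat two overlapping ranges of $N$. For $\ln N\le3\beta^{-1/20}$, sum rules and an exact bound on the spectrum determine the depletion, including its constant term. For $\ln N\ge\beta^{-1/20}$, form factors determine the dependence on $N$ uniformly in $\beta$, up to an unknown amplitude. The overlap fixes this amplitude without evaluating the determinants. The results are formulae (31)–(33) and (36).

## 2. Regime of moderately large $N$

We set $\hbar=2m=1$ and $\nu_0=2c$, and choose the unit of length so that $L=N$. Then $c=\pi^2\beta$ and
$$H=-\sum_i\partial_i^2+2c\sum_{i<l}\delta(x_i-x_l).\tag{2}$$
Let $\Psi$ be the normalized positive ground state and $E_N$ its energy. We write
$$J=N\sqrt\beta,\qquad k=2\pi j/L,\qquad \xi=|j|/J=|k|/(2\sqrt c).$$
In Sections 2–4 we assume $\beta\le\beta_0$, a small absolute constant, and $J\ge1$ unless stated otherwise. Constants in $O(\cdot)$ are absolute, and $o(1)$ refers to $\beta\to0$, $J\to\infty$. We also use states of $N'\in\{N-1,N,N+1\}$ particles on the same ring.

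*Convexity of the energy.* At fixed $L$ and $c$,
$$E_{m+1}+E_{m-1}\ge2E_m\qquad(m\ge1).\tag{3}$$
To see this, replace the ring by a finite lattice and represent Fock vectors by polynomials in variables $\zeta_x$, one for each site. Call a polynomial stable if it has no zero with all $\operatorname{Im}\zeta_x>0$. The kinetic semigroup is a linear substitution with a stochastic matrix, so it preserves stability. The interaction semigroup multiplies $\zeta_x^p$ by $a^{p(p-1)}$ with $0<a<1$. This is Laguerre's multiplier sequence, and positive multiplier sequences acting in one variable preserve stability [11].

By the theorems of Trotter and Hurwitz, $e^{-tH}(1+\sum_x\zeta_x)^{m+1}$ is stable. Setting all $\zeta_x$ equal gives a polynomial with real zeros, whose coefficients therefore obey $a_m^2\ge a_{m-1}a_{m+1}$. Up to a factor independent of $t$, $a_m$ is the expectation of $e^{-tH}$ in the constant $m$-particle function, which overlaps the ground state. We get (3) by letting $t\to\infty$ and then sending the lattice spacing to zero.

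*Kinetic and interaction energies.* Let $T$ and $V$ be these energies per particle in the $N'$-particle ground state. Let $\rho_k=\sum_ie^{ikx_i}$ and $S_j=\langle|\rho_k|^2\rangle/N'$. The first and third energy moments of the spectral measure of $\rho_k/\sqrt{N'}$ are [12]
$$m_1=k^2,\qquad m_3=k^4(k^2+u^2),\qquad u^2=4V+12T.$$
For the contact potential, $m_3$ is obtained as follows. We have $[H,\rho_k]=-2ikD_g$, where $g=e^{ikx}$ and $D_g=\sum_i\big(g(x_i)\partial_i+g'(x_i)/2\big)$. This vector field is tangent to the planes $x_i=x_l$, so $D_g$ maps the ground state into the form domain. For real $g$, $D_g$ generates a unitary change of variables $x\to\varphi(x)$, under which the energy per particle becomes the ring average of
$$T/\varphi'^2+V/\varphi'+\varphi''^2/(4\varphi'^4).$$
The second-order term is the average of $(3T+V)g'^2+g''^2/4$. Adding the cases $g=\cos kx$ and $g=\sin kx$ gives $m_3$.

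Hölder's inequality now yields
$$S_j\ge(m_1^3/m_3)^{1/2}=\frac{|k|}{\sqrt{k^2+u^2}}.\tag{4}$$
Expanding the $\delta$-function in a Fourier series and comparing the sum with an integral, we get
$$V=\frac cL\Big[N'-1+\sum_{j\ne0}(S_j-1)\Big]\ge c\,\frac{N'-1}{L}-\frac{cu}{\pi}.\tag{5}$$
The constant trial function gives $T+V\le c(N'-1)/L$. Hence $T\le cu/\pi=O(c^{3/2})$ and $u\le2\sqrt c\,(1+O(\sqrt c))$, whatever the value of $J$. For $J\ge1$,
$$T=O(c^{3/2}),\qquad V=c\,(1+O(\sqrt c)),\qquad u=2\sqrt c\,(1+O(\sqrt c)).\tag{6}$$

For $N'=N$ we also need the coefficients. Introduce Bogoliubov's functions
$$s(\xi)=\frac{\xi}{\sqrt{1+\xi^2}},\qquad n_B(\xi)=\frac{(1-s(\xi))^2}{4s(\xi)}.\tag{7}$$
Take the Gaussian trial state with $\langle a_k^\dagger a_k\rangle=n_B$ and $\langle a_ka_{-k}\rangle=-\sqrt{n_B(n_B+1)}$ for $\epsilon<\xi<1/\epsilon$. Let the mode $k=0$ be coherent, with amplitude such that the mean particle number is $N$, and let the other modes be empty. By Wick's theorem, the energy per unit length is
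$$c-\frac1{2L}\sum_{\epsilon<\xi<1/\epsilon}\left(k^2+2c-|k|\sqrt{k^2+4c}\right)+O_\epsilon(c^2).$$
By (3), this bounds $E_N/N$ from above. Since $V=c\,\partial_cE_N/N$, integrating (5) over the coupling gives a lower bound. As $\epsilon$ is arbitrary, the two bounds agree:
$$E_N/N=c-\tfrac{4}{3\pi}c^{3/2}(1+o(1)).$$
The energy is concave in $c$, so this relation may be differentiated:
$$V=c-\tfrac2\pi c^{3/2}(1+o(1)),\qquad T=\tfrac{2}{3\pi}c^{3/2}(1+o(1)).\tag{8}$$
By (5) and (8), the nonnegative differences between the two sides of (4) add up to $o(J)$. Therefore $S_{\lceil\xi J\rceil}\to s(\xi)$ in measure on bounded intervals of $\xi$.

*Excitation energies.* A complete set of $N'$-particle eigenstates is labelled by nondecreasing integer vectors $r$, through the Bethe equations [13–15]
$$L\lambda_i+\sum_l\theta(\lambda_{il})=2\pi\Big(i-\frac{N'+1}{2}+r_i\Big),\qquad\theta(x)=2\arctan\frac xc,\tag{9}$$
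where $\lambda_{il}=\lambda_i-\lambda_l$. The energy is $E(r)=\sum\lambda_i^2$, the momentum is $(2\pi/L)\sum r_i$, and the ground state has $r=0$. For every real nondecreasing $r$, the solution is unique, increasing in $i$, and smooth in $r$. The Jacobian of (9) is the symmetric Gaudin matrix,
$$(Ga)_i=La_i+\sum_lK(\lambda_{il})(a_i-a_l),\qquad K(x)=\frac{2c}{x^2+c^2}.$$

The matrix $G^{-1}$ maps nondecreasing vectors to nondecreasing vectors. Indeed, for a large number $d$, the matrix $d-G$ is nonnegative and has row sums $d-L$. It maps the step $1_{\{i>m\}}$ to the vector with entries $\sum_{l>m}K(\lambda_{il})$ for $i\le m$ and $d-L-\sum_{l\le m}K(\lambda_{il})$ for $i>m$. This vector is nondecreasing, because $K(x)$ decreases with $|x|$. It remains to use $G^{-1}=\sum_{p\ge0}(d-G)^p/d^{p+1}$.

Consider the path $tr$, $0\le t\le1$, and the nondecreasing vectors $a=G^{-1}r$ and $b=G^{-1}\lambda$. Since $\dot\lambda=2\pi a$, all $|\lambda_{il}|$ grow with $t$, and all $K(\lambda_{il})$ decrease. Therefore
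$$\dot E=4\pi\,a\cdot\lambda,\qquad\ddot E=2|\dot\lambda|^2-4\pi\sum_{i>l}\frac{dK(\lambda_{il})}{dt}(a_i-a_l)(b_i-b_l)\ge0.$$
At $t=0$, equations (9) take the form
$$L\lambda_i=\sum_{l\ne i}\phi_{il},\qquad\phi_{il}=2\arctan\frac{c}{\lambda_{il}},\tag{10}$$
and $\lambda_{il}K(\lambda_{il})=\sin\phi_{il}$. Hence
$$2L\,a\cdot\lambda-r\cdot\lambda=a\cdot(2L\lambda-G\lambda)=\sum_{i>l}(a_i-a_l)(\phi_{il}-\sin\phi_{il})\ge0.$$
Denoting the ground-state roots by $\lambda^0_i$, we obtain the exact inequality
$$E(r)-E(0)\ge\frac{2\pi}{L}\sum_ir_i\lambda^0_i.\tag{11}$$

Next we locate the largest ground-state roots. Put $\hat\lambda_i=\lambda^0_i/\sqrt{cN'/L}$ and $g(\zeta)=N'^{-1}\sum_i(\zeta-\hat\lambda_i)^{-1}$. Put $t_{il}=\lambda^0_{il}\phi_{il}/(2c)\in[0,1]$ for $i\ne l$, and $t_{ii}=0$. Symmetrizing (10) gives
$$\zeta g-1=\frac1{N'^2}\sum_{i,l}\frac{t_{il}}{(\zeta-\hat\lambda_i)(\zeta-\hat\lambda_l)},\qquad E_{N'}=\frac cL\sum_{i,l}t_{il}.$$
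By (6), the mean of $1-t_{il}$ is $O(\sqrt c)$. Thus $(2g-\zeta)^2=\zeta^2-4+O(\sqrt c/(\operatorname{Im}\zeta)^2)$.

Let $h=c^{1/16}$ and $\zeta=2-h+ih^3$. The right-hand side is then $-4h+O(h^2)$, so $|\operatorname{Im}g|=\sqrt h\,(1+O(h))$. If $\vartheta$ is the fraction of the $\hat\lambda_i$ above $2-2h$, then also $|\operatorname{Im}g|\le\vartheta h^{-3}+h$. Hence $\vartheta\ge h^{7/2}/2\gg\sqrt c$. In particular, more than $J$ roots exceed $2\sqrt c\,(1-O(h))$.

Subtract from $r$ its median entry $\bar r=r_{\lceil N'/2\rceil}$. The positive entries of the difference form a partition $\sigma$, and the moduli of the negative entries form a partition $\tau$. We call $M=|\sigma|+|\tau|$ the degree of the state. The momentum index is $j=\bar rN'+|\sigma|-|\tau|$, so $M\ge|j|$ whenever $|j|\le N'/2$.

A column of $\sigma$ or $\tau$ has height $m\le N'/2$. It contributes to the right-hand side of (11) the amount $\omega_m$, equal to $2\pi/L$ times the sum of the $m$ largest roots. On this range $\omega_m$ increases and $\omega_m/m$ decreases. The excitation energy is therefore at least $\omega_{|j|}$, and at least $M\omega_{\lfloor J\rfloor}/N$. Inserting the bound on the roots, we get
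$$E(r)-E(0)\ge2\sqrt c\,|k|\,(1-O(h))\quad(|j|\le J),\qquad E(r)-E(0)\ge\frac{cM}{N}.\tag{12}$$

*Occupation numbers.* Let $W_+$ be the expectation of $H-E_{N+1}$ in the unnormalized vector $a_k^\dagger\Psi$, and $W_-$ that of $H-E_{N-1}$ in $a_k\Psi$. The sum rule $\langle[a_k,[H,a_k^\dagger]]\rangle=k^2+4c$ [16] reads
$$W_++W_-=k^2+4c-(N_j+1)(E_{N+1}-E_N)+N_j(E_N-E_{N-1}).$$
Tracing out one particle of the $(N+1)$-particle ground state gives a trial state for $E_N$. It shows that $E_{N+1}-E_N\ge T+2V$, with $T$ and $V$ taken at $N'=N+1$. By (3) and (6),
$$W_++W_-\le k^2+2c\,(1+O(\sqrt c)).\tag{13}$$
Together with (12), this gives $N_j\le(1+O(h))(1+2\xi^2)/(4\xi)$ for $0<\xi\le1$. The levels with $\xi>1$ contain at most $NT/(4c)=O(J)$ atoms. Thus
$$1-N_0/N=O(\sqrt\beta\ln N).\tag{14}$$
For $J<1$, the same estimate follows from the bound on $T$ alone.

For a lower bound we use the uncertainty argument of Pitaevskii and Stringari [17]. The operator $b=a_0^\dagger a_k$ satisfies
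$$\langle[b,\rho_k]\rangle=N_0-N_j,\qquad\|b\Psi\|^2\le NN_j,\qquad\|b^\dagger\Psi\|^2\le N(N_j+1).$$
The Schwarz inequality then gives
$$\big(\sqrt{N_j}+\sqrt{N_j+1}\,\big)\sqrt{S_j}\ge(N_0-N_j)/N.\tag{15}$$

From here to the end of the section, let $\ln N\le3\beta^{-1/20}$, so that $h\ln N\to0$. By (14), the right-hand side of (15) is $1-O(h)$. By (12) and $m_1=k^2$, we have $S_j\le\xi(1+O(h))$ for $\xi\le1$. The upper and lower bounds therefore combine into
$$N_j=\frac{1+O(h)}{4\xi}+O(1)\qquad(0<\xi\le1).\tag{16}$$
Consequently, $\sum_{0<|j|\le\epsilon J}|N_j-n_B(\xi)|=O(\epsilon J)+o(J)$.

For the remaining levels, put $\mathcal N(\xi)=N_{\lceil\xi J\rceil}$. Since $(\sqrt{n_B}+\sqrt{n_B+1})\sqrt s=1$, inequality (15) and the convergence of $S_j$ imply $(n_B-\mathcal N)_+\to0$ locally in measure. By dominated convergence, $\int\xi^2(n_B-\mathcal N)_+\,d\xi\to0$. On the other hand, (8) gives
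$$\int_0^\infty\xi^2\mathcal N\,d\xi\le\frac{NT}{8cJ}=\frac1{12}+o(1),\qquad\text{while}\qquad\int_0^\infty\xi^2n_B\,d\xi=\frac1{12}.$$
Hence $\int\xi^2|\mathcal N-n_B|\,d\xi\to0$, and $\sum_{|j|>\epsilon J}|N_j-n_B(\xi)|=o(J)$ for every $\epsilon>0$.

We now use $n_B=1/(4\xi)+O(1)$ for small $\xi$, and $\int_\epsilon^\infty4n_B\,d\xi=\ln(2/\epsilon)-2+O(\epsilon)$. This gives
$$N-N_0=\frac J2\,\big(\ln2J+\gamma_E-2+o(1)\big).$$
The square of (14) is $o(\sqrt\beta)$, so the result may be exponentiated:
$$\frac{N_0}{N}=\left(\frac{\kappa+o(1)}{N\sqrt\beta}\right)^{\sqrt\beta/2},\qquad\kappa=\frac{e^{2-\gamma_E}}{2}\qquad(\ln N\le3\beta^{-1/20}).\tag{17}$$

## 3. Regime of very large $N$

Let now $\ln N\ge\beta^{-1/20}$. We write $\tilde O(X)$ for a quantity bounded by $C(\ln N)^CX$ with an absolute constant $C$. Every fixed power of $1/c$ is then $\tilde O(1)$. Estimates for smooth functions are meant to hold with any fixed number of derivatives. The word "const" denotes a number depending only on $c$, and $\delta=N^{-3/4}$.

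We split the form factor into smooth and discrete parts and sum over partitions as in [7–10]. What must be added is uniformity in $c$ and a bound on the omitted states.

Let $\hat K$ be the integral operator on $[-q,q]$ with kernel $K(x-y)/2\pi$. The Lieb–Liniger equation [13] determines $Z$ and $q$, and these define the Luttinger exponent [3]:
$$(1-\hat K)Z=1,\qquad\int_{-q}^qZ\,dx=2\pi,\qquad\eta=\frac1{2Z(q)^2}.\tag{18}$$
Since $Z\ge1$, we have $q\le\pi$ and $\eta\le1/2$. In the supremum norm, $\|\hat K\|\le(2/\pi)\arctan(\pi/c)$, so $(1-\hat K)^{-1}=\tilde O(1)$.

*The roots.* Let $\lambda_1,\dots,\lambda_N$ be the roots of $\Psi$. Let $\mu_1,\dots,\mu_{N-1}$ be the roots of a state $(\sigma,\tau)$ with $\bar r=0$ and degree $M\le N^{1/4}$. Define
$$Y_\lambda(x)=\frac1{2\pi}\Big[x+\frac1N\sum_i\theta(x-\lambda_i)\Big],$$
define $Y_\mu$ in the same way, and put $Y(x)=\int_0^xZ/2\pi$. These three functions have slope at least $1/2\pi$. Their derivatives, and those of their inverses, are $\tilde O(1)$.

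For either set of roots, let $2\pi I_i$ be the right-hand side of (9). Comparing sums with integrals shows that the numbers $Y^{-1}(I_i/N)$ satisfy (9) with error $\tilde O(1)$. Since $\theta$ is increasing, the maximum principle shows that they differ from the true roots by $\tilde O(1/N)$. Hence $Y_\lambda$ and $Y_\mu$ both equal $Y+\tilde O(1/N)$.

Let $\nu$ be the signed measure with mass $+1$ at each $\lambda_i$ and $-1$ at each $\mu_b$. The shift function
$$F(x)=\frac12+N\big(Y_\lambda(x)-Y_\mu(x)\big)=\frac12+\frac1{2\pi}\int\theta(x-x')\,d\nu(x')$$
is $\tilde O(1)$. The map $x\mapsto NY_\mu(x)+N/2$ sends $\lambda_i$ and $\mu_b$ to
$$s_i=i-F_i,\qquad y_b=b+r_b,\qquad\text{where }F_i=F(\lambda_i).\tag{19}$$
Let $g$ be a smooth function that is $\tilde O(1)$ near $[-q,q]$. A Taylor expansion in the new variable gives
$$\int g\,d\nu=g(q)-\int_{-q}^qFg'\,dx+\tilde O(\delta).\tag{20}$$
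Taking $g=\theta(x-\cdot)$, we find $F=f+\tilde O(\delta)$, where
$$(1-\hat K)f=\frac12+\frac{\theta(x-q)}{2\pi}.\tag{21}$$
The equation for $f-1/2$ has an odd right-hand side. Hence $f(-q)=1-f(q)$, and we call this number $z$.

To find $z$, treat $q$ as a free parameter and put $R_\pm=(1-\hat K)^{-1}K(\cdot\mp q)/2\pi>0$. Differentiating (21) and the first equation in (18) gives
$$f'=z(R_++R_-),\qquad\partial_qf=z(R_--R_+),$$
$$Z'=Z(q)(R_--R_+),\qquad\partial_qZ=Z(q)(R_++R_-).$$
Thus $dz/dq=-2zR_-(q)$ and $dZ(q)/dq=2Z(q)R_-(q)$. The product $zZ(q)$ keeps the value $1/2$ that it has at $q=0$, which is the identity of [18]. Therefore
$$2z^2=\eta,\qquad1/z=\tilde O(1),\qquad z\le f\le1-z\ \text{ on }[-q,q].\tag{22}$$
In particular, no $s_i$ is an integer, and so $\lambda_i\ne\mu_b$. Formula (20) becomes
$$\int g\,d\nu=\int g\,d\nu_\infty+\tilde O(\delta),\tag{23}$$
where $\nu_\infty$ is the probability measure with density $f'$ on $[-q,q]$ and atoms of mass $z$ at $\pm q$.

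*The form factor.* Define $\Omega$, the weights $w_i$ and the function $D$ by
$$\Omega(\zeta)=\frac{\prod_b(\mu_b-\zeta)}{\prod_i(\lambda_i-\zeta)}=\sum_i\frac{w_i}{\lambda_i-\zeta},\qquad D(x)=\sum_iw_iK(x-\lambda_i).$$
Then $\sum w_i=1$, and for real $x$
$$D(x)=2\operatorname{Im}\Omega(x+ic)=2|\Omega(x+ic)|\sin\pi F(x).$$
Let $\mathcal F=|\langle\sigma,\tau|\psi(0)|\Psi\rangle|^2$ for normalized states. We use the exact formula of [19], in the form given by Eqs. (17) and (38)–(41) of [20]; the passage to the continuum is justified in [9]. It reads
$$\mathcal F=\frac{\prod_{i>l}(\lambda_{il}^2+c^2)}{\prod_{a>b}(\mu_{ab}^2+c^2)}\;\frac{\Delta(\lambda)^2\Delta(\mu)^2}{\prod_{i,b}(\lambda_i-\mu_b)^2}\;\frac{(\det U)^2}{\det G_\lambda\det G_\mu}.\tag{24}$$
Here $\Delta$ is the Vandermonde product and, up to an overall sign,
$$U_{il}=\delta_{il}D(\lambda_i)-w_i\,[K(\lambda_{il})-K(\lambda_{Nl})],\qquad i,l\le N-1.$$

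The $N\times N$ matrix $\mathcal B_{il}=\delta_{il}D(\lambda_i)-w_iK(\lambda_{il})$ has the right null vector $w$ and the left null vector $(1,\dots,1)$. Hence $\det(\mathcal B+wv^T)$ is a fixed multiple of $v\cdot w$. Comparing the choices $v_l=K(\lambda_{Nl})$ and $v_l=D(\lambda_l)$, we obtain
$$\det U=\frac{\prod_iD(\lambda_i)}{\sum_iw_iD(\lambda_i)}\det(1-\mathcal P),\qquad\mathcal P_{il}=\Big(\frac{K(\lambda_{il})}{D(\lambda_i)}-1\Big)w_l.\tag{25}$$

Let $\mathcal C$ be the contour at distance $c^4$ from $[-q,q]$. By (23), on $\mathcal C$ we have
$$\Omega=\Omega_\infty(1+\tilde O(\delta)),\qquad\Omega_\infty(\zeta)=-\exp\Big[-\int\ln(\zeta-x)\,d\nu_\infty(x)\Big].$$
The function $\Omega_\infty$ maps the upper half-plane into itself and behaves as $-1/\zeta$ at infinity. It is therefore the Stieltjes transform of a probability measure $w_\infty$ on $[-q,q]$. The function $D_\infty=K*w_\infty$ has modulus at least $c/C$ on and inside $\mathcal C$, and $D=D_\infty+\tilde O(\delta)$ there.

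By the residue theorem, $\det(1-\mathcal P)$ equals the Fredholm determinant on $\mathcal C$ of the kernel
$$-\frac{1}{2\pi i}\Big(\frac{K(\zeta-\zeta')}{D(\zeta)}-1\Big)\Omega(\zeta').$$
This kernel differs by $\tilde O(\delta)$ from its limit $\mathcal P_\infty$. The range of $\mathcal P_\infty$ consists of functions analytic inside $\mathcal C$. On such functions it acts as the Markov kernel $K(x-x')\,dw_\infty(x')/D_\infty(x)$ minus the $w_\infty$-average.

This Markov kernel is at least $(c^2/C)\,dw_\infty$, so it contracts oscillations on $[-q,q]$ by the factor $1-c^2/C$. Since $\mathcal P_\infty$ annihilates constants, the Neumann series gives $(1-\mathcal P_\infty)^{-1}=\tilde O(1)$. Integrating the logarithmic derivative along the segment between the two kernels, we find $\det(1-\mathcal P)=\text{const}\cdot(1+\tilde O(\delta))$ with a nonzero constant. The denominator in (25) has the same form.

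For the Gaudin determinants,
$$\det G_\lambda=\det(1-\hat K)\,(1+\tilde O(\delta))\prod_i2\pi NY_\lambda'(\lambda_i),$$
and similarly for $\mu$. To check this, extract the last product and expand the logarithm of what remains in traces. The $p$-th trace is a Riemann sum for $\operatorname{tr}\hat K^p$. Replacing one summation at a time gives the error $\tilde O(\delta)\,p\,(1-c/C)^p$, and these errors add up to $\tilde O(\delta)$.

The first fraction in (24), multiplied by $\prod_i|\Omega(\lambda_i+ic)|^2$, equals
$$\frac1c\exp\Big[-\frac12\iint\ln\big((x-x')^2+c^2\big)\,d\nu\,d\nu\Big].$$
In the second fraction we pass to the variables (19). Together with the products extracted from the Gaudin determinants, this produces the factor
$$\frac{(2\pi)^{1-2N}}{N}\exp\Big[-\iint\ln\frac{Y_\mu(x)-Y_\mu(x')}{x-x'}\,d\nu\,d\nu\Big]\prod_i\Big(1-\frac{F'(\lambda_i)}{NY_\lambda'(\lambda_i)}\Big).$$
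Both double integrals equal $\text{const}+\tilde O(\delta)$ by (23). The last product is $e^{2z-1}(1+\tilde O(\delta))$. Altogether,
$$\mathcal F=\frac{\text{const}}{N}\,\mathcal D\,(1+\tilde O(\delta)),\qquad\mathcal D=\frac{\Delta(s)^2\Delta(y)^2}{\prod_{i,b}(s_i-y_b)^2}\prod_i\frac{\sin^2\pi F_i}{\pi^2},\tag{26}$$
with a positive constant.

*The discrete factor.* Keep the $s_i$ fixed, and let $\mathcal D_0$ be the value of $\mathcal D$ at $y_b=b$. Put
$$\ell_m(a,b)=\ln\frac{m(m-a+b)}{(m-a)(m+b)},\qquad\ell_m(a)=\ell_m(a,a).$$
Adjoining the point $y_N=N$ and using Euler's product for the sine, we get the identity
$$\begin{aligned}\ln\mathcal D_0={}&\sum_{i\ne l}\Big[\ell_{i-l}(F_i,F_l)-\tfrac12\ell_{i-l}(F_i)-\tfrac12\ell_{i-l}(F_l)\Big]\\&-\sum_i\sum_{m\ge i}\ell_m(F_i)-\sum_i\sum_{m>N-i}\ell_m(F_i)+2\sum_{i<N}\ln\Big(1+\frac{F_i}{N-i}\Big)+2\ln F_N.\end{aligned}$$
Here $F_i$ is a smooth function of $i/N$, within $\tilde O(\delta)$ of a fixed function that increases from $z$ to $1-z$. On this range, $\ell_m(a,b)=ab/m^2+\tilde O(|m|^{-3})$.

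With $m=i-l$, the square bracket therefore equals
$$-\frac{(F_i-F_l)^2}{2m^2}+\frac{g_m(i/N)}{N}+\tilde O\Big(\frac1{N^2|m|}\Big),$$
where $g_m=\tilde O(m^{-2})$ is smooth and within $\tilde O(\delta m^{-2})$ of a fixed function. The first two terms give Riemann sums. Thus the first line is $\text{const}+\tilde O(\delta)$.

In the three sums over $i$ in the second line, the summands are
$$\frac{F_i^2}{i},\qquad\frac{F_i^2}{N+1-i},\qquad\frac{F_i}{N-i},$$
up to remainders that are smooth in $F_i$ and decay as the inverse square of the respective denominator. Each sum is therefore $\ln N$ times the numerator at the corresponding end, plus $\text{const}+\tilde O(\delta)$. The total coefficient of $\ln N$ is $-z^2-(1-z)^2+2(1-z)=1-\eta$. Hence
$$\mathcal D_0=\text{const}\cdot N^{1-\eta}(1+\tilde O(\delta)).$$

To pass from $\mathcal D_0$ to $\mathcal D$, put $Q(y)=\prod_i(y-s_i)$. A box of $\sigma$ with content $d$ (column number minus row number) moves one point from $y=N+d-1$ to $y+1$. If all $F_i$ were equal to $1-z$, the ratio $Q(y)/Q(y+1)$ would telescope to $(d-z)/(N+d-z)$. The actual $F_i$ change its logarithm by
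$$\sum_i\tilde O\Big(\frac{|F_i-1+z|}{1+(y-i)^2}\Big)=\tilde O(\delta).$$
So each box of $\sigma$ contributes $(d-z)(1+\tilde O(\delta))/N$. The same holds for the boxes of $\tau$, by comparison with $F_i=z$.

By the hook-content formula [21], $\sigma$ alone multiplies $\Delta(y)$ by $\prod(N-1+d)/\text{hook}$, and likewise for $\tau$. Their joint effect differs from the product of the two by a factor $1+O(M^2/N^2)$. Since $M\delta\le N^{-1/2}$, we conclude that
$$\mathcal F=AN^{-\eta}\,p(\sigma)\,p(\tau)\,\big(1+\tilde O(N^{-1/2})\big),\qquad p(\sigma)=\prod_{\text{boxes}}\Big(\frac{d-z}{\text{hook}}\Big)^2,\tag{27}$$
where $A>0$ depends only on $\beta$. Since $\mathcal F\le1$, we have $AN^{-\eta}\le2$.

*Summation over states.* The ratio $N_j/N$ is the sum of the squared form factors over all states with momentum $-k$. Let $|j|\le N^{1/10}$. By (12) and (13), the states of degree $M>N^{1/4}$ contribute at most $W_-/(cN^{1/4})\le3N^{-1/4}$. These include all states with $\bar r\ne0$.

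For the other states we use (27). Cauchy's identity for Schur functions [21], continued polynomially in the number of variables, gives
$$\sum_{|\sigma|=m}p(\sigma)=b_m:=\frac{(\eta/2)_m}{m!}=O(m^{\eta/2-1}),$$
where $(a)_m=a(a+1)\cdots(a+m-1)$. Therefore
$$\frac{N_j}{N}=AN^{-\eta}B_j+O\big(N^{(\eta-1)/4}\big)\qquad(\ln N\ge\beta^{-1/20}),\tag{28}$$
where, by Gauss's summation theorem,
$$B_j=\sum_{m\ge0}b_mb_{m+|j|}=\frac{\Gamma(1-\eta)}{\Gamma(1-\eta/2)^2}\,\frac{(\eta/2)_{|j|}}{(1-\eta/2)_{|j|}}.\tag{29}$$
The constant in the error term of (28) does not depend on $\beta$.

## 4. Regime of arbitrary $N$

Put $N_*=\lceil\exp\beta^{-1/20}\rceil$. Formulae (17) and (28) both apply at $N=N_*$ and at $N=N_*^2$. At these two points $N_0/N\to1$, and the error in (28) is $O(N_*^{-1/8})=o(\sqrt\beta)$. Hence, at both points,
$$\ln(AB_0)-\eta\ln N=\frac{\sqrt\beta}{2}\ln\frac{\kappa}{N\sqrt\beta}+o(\sqrt\beta).$$
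Subtracting one relation from the other and substituting back, we get
$$\Big(\eta-\frac{\sqrt\beta}{2}\Big)\ln N_*=o(\sqrt\beta),\qquad AB_0=\Big(\frac{\kappa+o(1)}{\sqrt\beta}\Big)^{\eta}.\tag{30}$$

For $N\le N_*$, the first relation allows us to replace the exponent in (17) by $\eta$. In this range $N_j$ is given by (16), and $|j|^\eta\to1$.

For $N\ge N_*$, we insert the second relation into (28). With $\chi_j=\sum_{l=1}^{|j|}1/l-1/(2|j|)$, formula (29) gives, uniformly in $j\ne0$,
$$\frac{B_j}{B_0}=\frac{\eta}{2|j|}\exp\big(\eta\chi_j+O(\eta^2)\big).$$
The relative error in (28) is then $O(N^{-1/10}/\eta)=o(\eta)$ for $|j|\le N^{1/10}$.

This proves the main result. *If $\beta\to0$ and $N\sqrt\beta\to\infty$ in any manner, then*
$$\frac{N_0}{N}=\left(\frac{\kappa+o(1)}{N\sqrt\beta}\right)^{\eta},\qquad\kappa=\frac{e^{2-\gamma_E}}{2}=2.074\ldots,\tag{31}$$
$$\frac{N_j}{N_0}=\frac{\eta\,(1+o(1))}{2|j|^{1-\eta}}\qquad\text{uniformly for }1\le|j|\le(N\sqrt\beta)^{1/10},\tag{32}$$
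*where $\eta$ is given by (18) and $\eta/\sqrt\beta\to1/2$.*

If $N\sqrt\beta$ stays bounded, then $N_0/N\to1$ by (14). Combining the two cases, we obtain
$$\lim_{\beta\to0}\ \sup_{N\ge2}\Big|\frac{N_0}{N}-N^{-\sqrt\beta/2}\Big|=0.\tag{33}$$
Thus, at weak coupling, the condensation is complete exactly when $\sqrt\beta\ln N\to0$. The condensate fraction vanishes exactly when $\sqrt\beta\ln N\to\infty$.

Let us compare this with earlier work. Formulae (31) and (32) confirm the structure of (1) and correct it in two places. The constant $2$ becomes $\kappa$, and the exponent $\sqrt\beta/2$ becomes $\eta$. With the standard expansion $\eta=\sqrt\beta/2-\beta/8+\dots$ [5], which the proof does not use, the relative error of (1) for $N_0$ tends to zero only when $\beta\ln N\to0$. The relative error of (31) is $o(\sqrt\beta)$, however large $N$ is.

The numbers $AN^{-\eta}B_j$ are the Fourier coefficients of $A\,[2N\sin(\pi R/L)]^{-\eta}$, the form of $F_1(R)$ predicted in [3, 5]. Since $B_0=1+O(\eta^2)$, formula (30) gives $A$ the weak-coupling value found by Popov [2] and by Mora and Castin [4]. The exponent, this shape and the value of $\kappa$ are due to those authors. Here they are established for the low Fourier coefficients of the exact density matrix, uniformly in $N$.

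From numerical data for $N\le400$, Sato, Kaminishi and Deguchi [22] proposed that the lines of constant condensate fraction are power laws in $N$. Formula (33) shows that this cannot persist for large $N$. On the line $N_0/N=e^{-t}$ one has $\beta\sim4t^2/\ln^2N$.

## 5. Possible fragmentation

We now fix $j\ne0$ and maximize $N_j/N$ over the coupling, for $N\to\infty$.

For $\beta<(\ln N)^{-20}$, estimate (14) gives $N_j/N=o(1/\ln N)$. For $(\ln N)^{-20}\le\beta\le\beta_0$, Section 4 gives
$$\frac{N_j}{N}=\frac{\eta}{2|j|}\exp\big[-\eta\,(\ln(\eta N)+C_j+\varepsilon)\big],\qquad C_j=\ln4+\gamma_E-2-\chi_j,\tag{34}$$
where $\varepsilon$ is bounded and tends to zero with $\beta$. With $t=\eta\ln N$, the right-hand side is $te^{-t(1+o(1))}/(2|j|\ln N)$. Hence $t\to1$ at the maximum. There the bracket in (34) equals $\ln N-\ln\ln N+C_j+o(1)$, and we can use $\max_\eta\eta e^{-\eta\Lambda}=1/(e\Lambda)$.

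It remains to exclude $\beta\ge\beta_0$. Differentiating (10) in $c$ gives, for nondecreasing $r$ and $a=G^{-1}r$,
$$r\cdot\partial_c\lambda^0=\frac1c\sum_{i>l}(a_i-a_l)\sin\phi_{il}\ge0.$$
Inequality (11) holds at every coupling, and its right-hand side thus grows with $c$. By the derivation of (12) at $\beta=\beta_0$, we have $H-E_N\ge v_0|P|$ for total momenta $|P|\le\pi$, with the same $v_0>0$ for all $\beta\ge\beta_0$.

Let $\|\cdot\|_p$ be the $L^p$ norm for the measure $|\Psi|^2$, and let $d_p$ be this norm of the number of atoms in a unit interval. Put
$$g_s(x)=\sum_{1\le l\le N/20}\hat g_l\,e^{2\pi l(ix-s)/L},\qquad X_s=\sum_ig_s(x_i).$$
For $p\le8$, the vector $X_s^p\Psi=e^{-sP}X_0^p\Psi$ contains only momenta in $(0,\pi)$. Therefore
$$-\partial_s\|X_s\|_{2p}^{2p}\le\frac{2p^2}{v_0}\Big\langle|X_s|^{2p-2}\sum_i|g_s'(x_i)|^2\Big\rangle\le Cd_p\|X_s\|_{2p}^{2p-2}\int_0^L|g_s'|^2dx.$$
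The last step uses Hölder's inequality, a division of the ring into unit intervals, and the boundedness of the frequencies. Integration over $s$ yields
$$\|X_0\|_{2p}^2\le Cd_p\sum_ll\,|\hat g_l|^2.\tag{35}$$

First take for $\hat g_l$ the Fourier coefficients of a Fejér kernel whose width and height are of order one. Then (35) gives $d_{2p}\le C(1+\sqrt{d_p})$. Since $d_1=1$, we get $d_8\le C$.

Next take $\hat g_l=1/l$. Put $\ell=g_0(0)\sim\ln N$ and $X(x)=\sum_ig_0(x_i-x)$. By (35), the $L^{16}$ norms of $X(x)$ and $X'(x)$ are $O(\sqrt\ell)$. Hence
$$\langle|X(x_1)|^8\rangle\le d_2\,\big\|\max_{0\le x\le1}|X(x)|\big\|_{16}^8=O(\ell^4).$$
Consider $\Xi=\sum_{i\ge2}g_0(x_i-x_1)=X(x_1)-\ell$. By Markov's inequality, $\Psi$ has squared norm $O(\ell^{-4})$ on the set $|\Xi|\le\ell/2$.

The function $\bar\Psi=L^{-1}\int\Psi\,dx_1$ satisfies $|\bar\Psi|^2\le L^{-1}\int|\Psi(x',x_2,\dots,x_N)|^2dx'$. In the latter measure, $x_1$ is independent of the configuration $(x',x_2,\dots,x_N)$. If $X$ is built from that configuration, then $\Xi=X(x_1)-g_0(x'-x_1)$. The ring average of $|g_0|^8$ is bounded, so $\bar\Psi$ has squared norm $O(\ell^{-4})$ on the complementary set $|\Xi|>\ell/2$.

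It follows that $N_0/N=\langle\Psi,\bar\Psi\rangle=O(1/\ln^2N)$. Since $\Psi\ge0$, we have $N_j\le N_0$, and the couplings $\beta\ge\beta_0$ are excluded. *Thus, for fixed $j\ne0$ and $N\to\infty$,*
$$\sup_{\beta>0}\frac{N_j}{N}=\frac{1}{2e|j|\,\big(\ln N-\ln\ln N+C_j+o(1)\big)},\tag{36}$$
*and the optimal coupling is $\beta\sim4/\ln^2N$.* At this coupling $N_0/N\to1/e$.

No choice of the coupling therefore puts a finite fraction of the atoms on a fixed level $j\ne0$. The fraction decreases only logarithmically, however. For $N=10^{10}$ and $j=1$, formula (36) without the $o(1)$ term gives $0.0095$, close to the value $0.0092$ quoted in [1].

## 6. Conclusion

We have found the occupation numbers of the low levels in the exact ground state of weakly interacting point bosons, with errors controlled uniformly in the number of particles. The new results are the proof of (31) and (32), including Popov's constant; the sharp criterion for condensation that follows from (33); and the optimal fragmentation (36). The proofs rest on the spectral inequality (11) and on the overlap of the sum-rule and form-factor regimes.

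The analysis uses the contact form of the interaction and the periodic geometry. It does not cover potentials of finite range, traps, or pointwise asymptotics of $F_1(R)$, and it gives no explicit rate for the $o(1)$ term in (31).
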